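\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumerate}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\bfa}{\mathbf{a}}
\newcommand{\bfe}{\mathbf{e}}
\newcommand{\bfn}{\mathbf{n}}
\newcommand{\bfu}{\mathbf{u}}
\newcommand{\bfx}{\mathbf{x}}

\title{A local-global principle for rational functions\\ with prescribed ramification}
\author{Claude}
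\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On a tropical curve without vertex weights, the realizability problem for principal divisors reduces to the Hurwitz existence problem for rational functions. We solve the latter when the ramification indices are bounded and the degree is large, outside an explicit set that contains $O((\log x)^2)$ passports of degree at most $x$. The number of critical values is arbitrary and no coprimality is assumed. A passport is realizable if and only if one equation in conjugacy classes can be solved in certain central extensions of the spherical and Euclidean orbifold groups. The main step removes a superfluous critical point from a rational function by attaching an inseparable map in characteristic $p$ and lifting the result to characteristic zero.
\end{abstract}

\section{Introduction}

\subsection{Tropical principal divisors and the Hurwitz existence problem}

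Let $D$ be a principal divisor on a tropical curve $\Gamma$. One calls $(\Gamma,D)$ \emph{realizable} if it is the tropicalization, in residue characteristic zero, of a smooth curve with a principal divisor having the same multiplicities. Ulirsch and Zakharov \cite{UZ} separate this condition into a polyhedral part and a discrete part. The first asks for a suitable harmonic morphism from a modification of $\Gamma$ to a tree, and it cuts out their tropical double ramification locus. The second asks that the morphism be modeled, at each vertex, on a branched cover of the sphere. If $\Gamma$ has no vertex weights, this is the following question of Hurwitz \cite{Hur}.

A \emph{passport} of degree $d$ is a tuple $\pi=(\pi_1,\ldots,\pi_n)$ of partitions of $d$ whose lengths $\ell(\pi_i)$ satisfy the Riemann--Hurwitz condition
\begin{equation}\label{eq_RH}
\sum_{i=1}^n\big(d-\ell(\pi_i)\big)=2d-2 .
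\end{equation}
It is \emph{realizable} if some $f\in\CC(x)$ of degree $d$ has the ramification profiles $\pi_1,\ldots,\pi_n$ over $n$ distinct points. The \emph{Hurwitz existence problem} for rational functions asks which passports are realizable.

Many infinite families of non-realizable passports are known, most of them built from partitions whose parts are nearly all divisible by a common number. In this article we show that, for bounded parts and large degree, a single group-theoretic obstruction accounts for all non-realizable passports outside a very sparse set.

\subsection{A local-global principle}

A \emph{signature} is a tuple $k=(k_1,\ldots,k_n)$ of positive integers. We call it \emph{spherical} if its entries different from $1$ are, up to order,
\[
(2,2,j)\ \text{ with } j\geq2,\qquad (2,3,3),\qquad (2,3,4),\qquad\text{or}\qquad (2,3,5),
\]
and \emph{Euclidean} if they are $(2,2,2,2)$, $(3,3,3)$, $(2,4,4)$, or $(2,3,6)$. To a signature we attach the group
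\[
G_k=\big\langle g_1,\ldots,g_n\ \big|\ g_i^{k_i}=1 \text{ for all } i,\ \ z:=g_1\cdots g_n \text{ is central}\big\rangle .
\]

\begin{definition}
A passport $\pi$ of degree $d$ is \emph{solvable in $G_k$} if $z^d$ is a product of conjugates of the elements $g_i^m$, with one factor for every $i$ and every part $m$ of $\pi_i$. A \emph{defect} of $\pi$ for $k$ is a part of some $\pi_i$ that is not divisible by $k_i$.
\end{definition}

Conjugacy classes commute as sets, so the order of the factors is irrelevant. Only the defects give non-trivial factors. For spherical $k$ the group $G_k$ is finite (Section \ref{sec_finite}). For Euclidean $k$ solvability means that an explicit quadratic form represents $d$ (Lemma \ref{lem_area}).

We call $\pi$ \emph{$K$-special} if it has exactly four defects for a signature of type $(3,3,3)$, $(2,4,4)$, or $(2,3,6)$, and its degree is $2^a3^bd_0$ with $d_0\leq K$. For fixed $K$ there are $O((\log x)^2)$ such passports of degree at most $x$, if trivial partitions are ignored. The following is our main result.

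\begin{maintheorem}\label{thm_main}
For every $M$ there is a constant $K=K(M)$ with the following property. Let $\pi$ be a passport of degree $d\geq K$ whose parts are at most $M$, and suppose that $\pi$ is not $K$-special. Then the following are equivalent.
\begin{enumerate}[(i)]
\item $\pi$ is realizable.
\item $\pi$ is solvable in $G_k$ for every spherical or Euclidean signature $k$.
\item $\pi$ is solvable in $G_k$ for every spherical or Euclidean signature $k$ for which it has at most $K$ defects.
\end{enumerate}
\end{maintheorem}

Neither the bound on the parts nor the exclusion of special passports can be removed (Section \ref{sec_examples}). We do not determine which special passports are realizable, and the proof gives no value for $K(M)$.

To state the tropical consequence, call a finite effective harmonic morphism $\varphi$ from a tropical modification of $\Gamma$ to a tree with legs $0$ and $\infty$ a \emph{tree cover for $D$} if $\varphi^*0-\varphi^*\infty$ stabilizes to $D$. Each vertex of weight zero has a \emph{local passport} (Section \ref{sec_proofs}).

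\begin{maintheorem}\label{thm_tropical}
Let $D$ be a principal divisor on a stable tropical curve $\Gamma$ with all vertex weights zero. Let $M\geq2$, and let $\varphi$ be a tree cover for $D$ whose dilation factors are at most $M$. Then all local Hurwitz numbers of $\varphi$ are non-zero if and only if
\begin{enumerate}[(i)]
\item every local passport is solvable in $G_k$ for all spherical and Euclidean $k$, and
\item every local passport that has degree less than $K(M)$ or is $K(M)$-special is realizable.
\end{enumerate}
In this case $(\Gamma,D)$ is realizable.
\end{maintheorem}

The proof of Theorem \ref{thm_main} has two cases.
\begin{itemize}
\item Suppose that some $\pi_i$ has many parts of each of two sizes. A solution in $G_k$ gives a rational function of bounded degree that has the right defects, but also superfluous critical points. We delete these one at a time by a gluing theorem in mixed characteristic (Theorem \ref{thm_gluing}), using a new prime each time. Vinogradov's theorem lets us end in the degree $d$.
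\item Otherwise $\pi$ describes a flat sphere with boundedly many cone points. We then need a lattice point of prescribed area in an open set of periods, and the circle method provides one.
\end{itemize}

\subsection{Related work}

\subsubsection{The Hurwitz existence problem}

The reduction of tropical lifting problems to Hurwitz numbers goes back to \cite{Cap,ABBR,CMR}. The basic reference on the existence problem is the paper of Edmonds, Kulkarni, and Stong \cite{EKS}. Baroni and Petronio \cite{BP} solve it when one partition has two parts, and Wang et al.\ \cite{Wang} list the exceptions with three critical values up to degree $31$. Song, Wen, and Zhang \cite{SWZ} recently proved, in every genus, that there are no exceptions in prime degree. A conjecture of Zieve (see \cite{LSXYZ}) predicts realizability, apart from Euclidean cases, when the parts of each partition have no common factor. It makes no prediction otherwise. Theorem \ref{thm_main} gives a necessary and sufficient condition that also covers partitions with common factors.

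\subsubsection{Holonomy and flat surfaces}

Spherical and Euclidean holonomy is a well-known source of obstructions; see Pascali and Petronio \cite{PP}, Izmestiev et al.\ \cite{IKRSS,Izm}, and Pakovich \cite{Pak}. Our contribution is the converse. The closest earlier existence results concern particular families. These include coverings between Euclidean orbifolds \cite{PP}, the almost regular families of K\"onig, Leitner, and Neftin \cite{KLN}, the tetrahedral families of Adrianov and Kreines \cite{AK}, and Eberhard-type theorems such as \cite{DGMS}. Section \ref{sec_euclid} builds on Thurston's description \cite{Thu} of triangulated spheres as lattice points in a Hermitian space.

\subsubsection{Lifting from characteristic $p$}

The use of inseparable reduction in the existence problem is due to \cite{SWZ}, where it rests on work of Henrio \cite{Hen} and Wewers \cite{Wew}. The two cases of Theorem \ref{thm_gluing} are modeled on the new and the primitive tails of \cite{Wew}, and the equations \eqref{eq_moments} are of the kind studied in \cite{Hen}. In place of their lifting theorems we count equations over the Witt ring, in the manner of Mori \cite{Mor}. This lets us attach an arbitrary rational function of degree less than $p$, so that the construction can be iterated.

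\setcounter{tocdepth}{2}
\tableofcontents

\section{Preliminaries}

\subsection{Passports}

We say that the parts of $\pi_i$ have \emph{color} $i$. Sums and products over parts count multiplicities, and a symbol such as $a_m$ denotes one object for each part $m$. An \emph{extra $e$-cycle} is an additional partition $(e,1,\ldots,1)$. For a prime $p$ we write $\FF=\overline{\FF}_p$. We use the following standard facts about rational functions over algebraically closed fields. Here $\lambda_1,\ldots,\lambda_n$ are distinct points of $\PP^1$.

\begin{enumerate}
\item[(P1)] The ramification indices of a separable function $f$ of degree $d$ satisfy $\sum(e_x-1)\leq2d-2$, and equality forces $f$ to be tame. In particular, let $\pi$ be a passport and suppose that the fiber over each $\lambda_i$ is a divisor $\sum_{m\in\pi_i}m[a_m]$. Then the $a_m$ are distinct, $f$ is tame, and $f$ has no other critical values.
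\item[(P2)] Up to automorphisms of the source, there are finitely many tame functions of given degree with critical values among the $\lambda_i$. A realizable passport of degree less than $p$ is realized over $\FF$ for every choice of the $\lambda_i$. Both facts follow from \cite[Exp.~XIII, Cor.~2.12]{SGA}. A passport realized over some field of characteristic zero is realizable.
\item[(P3)] A realizable passport stays realizable if a partition is replaced by the appropriate number of extra $2$-cycles. It also stays realizable if the parts greater than $1$ of a partition are distributed among several partitions. To see this, factor the monodromy permutation.
\end{enumerate}

We also use \emph{grafting}. Take two branched covers $S^2\to\PP^1$ and an arc in each, both mapping homeomorphically onto the same arc of $\PP^1$ and having no critical points in their interiors. Slit both spheres along the arcs and glue them crosswise. The result is a branched cover $S^2\to\PP^1$. The local degrees add at the two ends of the slit and are unchanged elsewhere.

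\subsection{Solvability and superfluous critical points}

Let $G_\infty$ be defined like $G_k$, without the relations $g_i^{k_i}=1$. Its abelianization is $\Z^n$, and $G_\infty/\langle z\rangle$ is the fundamental group of $\PP^1(\CC)\setminus\{\lambda_1,\ldots,\lambda_n\}$. The next lemma is a case of a theorem of Edmonds \cite{Edm}; we include a proof.

\begin{lemma}\label{lem_formal}
Let $\pi_1,\ldots,\pi_n$ be partitions of $d$. Then $z^d\in G_\infty$ is a product of conjugates of the $g_i^m$, one for each part, if and only if adding some number of extra $2$-cycles gives a realizable passport. In particular, a realizable passport is solvable in every $G_k$.
\end{lemma}

\begin{proof}
Given a realization, suitable loops around the preimages of the $\lambda_i$ have product $1$. So a product of the stated kind is a power of $z$. The abelianization shows that the exponent is $d$.

Conversely, the relation gives a continuous map $S^2\to\PP^1$ for which the preimage of $\lambda_i$ has one point for each part $m$ of $\pi_i$, with local form $x\mapsto x^m$. Join $\lambda_n$ to the other $\lambda_i$ by a star of arcs, and make the map transverse to these arcs. Discard the circles without vertices from the preimage of the star. What remains is a plane graph whose vertices are the preimages of the $\lambda_i$.

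All local degrees are positive, so comparing coorientations shows that each edge joins vertices of different colors. We may therefore map the edges homeomorphically. This map respects the cyclic orders at the vertices, so it extends to a branched cover from a ribbon neighborhood of the graph to a disc neighborhood of the star. Cap off all boundary circles. We obtain a cover of $\PP^1$ by a disjoint union of spheres, with profiles $\pi_i$ and at most one more branch point. Split that point into simple ones, and connect the spheres by grafting along short general arcs.
\end{proof}

\subsection{The spherical signatures}\label{sec_finite}

For the four spherical types, $G_k$ is the finite reflection group $G(2j,2,2)$, $G_7$, $G_{11}$, or $G_{19}$ in $U(2)$ \cite{BMR}. The orders are $4j^2$, $144$, $576$, and $3600$. The following examples explain what solvability means. They are not needed for the proof of Theorem \ref{thm_main}. Note that the equation always holds in the abelianization of $G_k$.

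\begin{example}[Dihedral signatures]\label{ex_dihedral}
Let $k=(2,2,j,1,\ldots,1)$. The element $\rho=g_1g_2$ has order $2j$. The classes of $g_1$ and $g_2$ are cosets of the commutator subgroup $\langle\rho^2\rangle$. So $\pi$ is solvable as soon as $\pi_1$ or $\pi_2$ has an odd part. The conjugates of $g_3$ are $z\rho^{\pm1}$. Hence, if all parts of $\pi_1$ and $\pi_2$ are even, $\pi$ is solvable if and only if some submultiset of $\pi_3$ has sum $d/2$ modulo $j$.
\end{example}

\begin{example}[Platonic signatures]
For the other three types $G_k/\langle z\rangle$ is $A_4$, $S_4$, or $A_5$. A passport with exactly one defect is never solvable, as one sees in this quotient.

With at least $120$ defects there is no condition beyond the dihedral ones. Indeed, multiplying a set by the class of $g$ enlarges it, unless it is invariant under $[g,G_k]$. For a defect this normal subgroup of $G_k$ contains $Q_8$, $Q_8$, or $SL_2(\FF_5)$, respectively. The product of classes stays in one coset of the commutator subgroup, whose order is $8$, $24$, or $120$. So it fills this coset in the first and third cases. In the second case the equation reduces to the one for $(2,3,2)$.
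\end{example}

\subsection{Sequences of passports}\label{sec_sequences}

\begin{definition}
A sequence of passports with parts at most $M$ and with $d\to\infty$ is \emph{convergent} if $n$ is constant and, for each pair $(i,m)$, the number of parts $m$ of color $i$ either is constant or tends to infinity. Accordingly we call these parts \emph{rare} or \emph{abundant}. The \emph{limit signature} $k$ is defined by letting $k_i$ be the greatest common divisor of the abundant sizes of color $i$.
\end{definition}

We have $n\geq3$, since the parts are bounded. For any signature, condition \eqref{eq_RH} can be written as
\begin{equation}\label{eq_GB}
d\Big(2-\sum_i\big(1-\tfrac1{k_i}\big)\Big)=2+\sum_i\sum_{m\in\pi_i}\Big(\frac m{k_i}-1\Big).
\end{equation}
Apply this to the limit signature. If every color has only one abundant size, the right side is constant, so $k$ is Euclidean. Otherwise the right side tends to $+\infty$, so $k$ is spherical or has at most two entries different from $1$. In the last case $G_k$ is abelian and every passport is solvable in it.

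\section{Lifting inseparable maps}

In this section $R$ is the ring of Witt vectors of $\FF$, and $n\geq3$.

\subsection{Frobenius data}

Let $\psi\in\FF(x)$ have degree $N<p$ and critical values among $\lambda_1,\ldots,\lambda_n$. Put $F(x)=\psi(x^p)$ and $D=Np$. The points $c$ of the fibers $F^{-1}(\lambda_i)$ are called \emph{clusters}. We write $p\nu_c$ for the multiplicity of $F$ at $c$.

\begin{definition}
A \emph{Frobenius datum} consists of $\psi$ and a partition $\mu_c$ of $p\nu_c$ for each cluster $c$, such that no proper non-empty submultiset of $\mu_c$ has sum divisible by $p$. We write $\mu_i$ for the union of the $\mu_c$ over $\lambda_i$, and put
\[
\delta_c=p\nu_c-\ell(\mu_c),\qquad j_c=p-\ell(\mu_c).
\]
\end{definition}

The pigeonhole principle gives $0\leq j_c<p$. The Riemann--Hurwitz formula for $\psi$ gives
\begin{equation}\label{eq_jsum}
\sum_c j_c=\sum_c\delta_c-2D+2p .
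\end{equation}

\begin{lemma}\label{lem_rigid}
Let $f\in\FF(x)$ be inseparable of degree $D$, with fibers $\sum_{m\in\mu_i}m[a_m]$ over the $\lambda_i$. Suppose that points $a_m$ belonging to different $\mu_c$ are distinct. Then points belonging to the same $\mu_c$ coincide, and there are finitely many such $f$ up to automorphisms of the source.
\end{lemma}

\begin{proof}
Write $f=\psi_1(x^p)$. All multiplicities of $f$ are divisible by $p$, which gives the first claim. So $\psi_1$ has the same passport as $\psi$. It is separable since $N<p$, and (P1) and (P2) apply.
\end{proof}

\begin{proposition}\label{prop_base}
If the partitions $(\mu_1,\ldots,\mu_n)$ of a Frobenius datum form a passport, then it is realizable.
\end{proposition}

\begin{proof}
Choose coordinates in which the clusters and the $\lambda_i$ are finite, and lift the $\lambda_i$ to $R$. Consider the $R$-scheme defined by
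\[
A-\lambda_iB=u_i\prod_{m\in\mu_i}(x-a_m)^m\qquad(i=1,\ldots,n).
\]
The unknowns are the $u_i$, the $a_m$, and two polynomials $A,B$ of degree at most $D$. By \eqref{eq_RH} there are four more unknowns than equations. So the local ring at the $\FF$-point given by $F$ has dimension at least $5$.

Near this point $A/B$ has degree $D$. On the special fiber there are finitely many possibilities for $A/B$ up to $PGL_2$. This follows from (P1) and (P2) if $A/B$ is separable, and from Lemma \ref{lem_rigid} if it is not. Allowing for a common scalar in $A$ and $B$, the special fiber has local dimension at most $4$. Hence $p$ is not nilpotent in the local ring, which therefore has a point of characteristic zero. Now apply (P1).
\end{proof}

\subsection{Stationary points}

Suppose that $\sum j_c=2p+e-1$ with $1\leq e<p$. Let $\xi\in\PP^1(\FF)$ be different from the clusters with $j_c>0$. For a point $o\neq\xi$, let $\eta_\xi$ be a differential form with divisor
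\[
\sum_c j_c[c]-(e+1)[\xi]-2p[o].
\]
We call $\xi$ \emph{stationary} if $\eta_\xi$ has residue zero at $\xi$. Since $e<p$, this condition is unchanged when $\eta_\xi$ is multiplied by a $p$-th power that is a unit at $\xi$. In particular it does not depend on $o$.

In a coordinate in which all clusters are finite, put $H=\prod(x-c)^{j_c}$. A finite point $\xi$ with $H(\xi)\neq0$ is stationary if and only if the derivative $H^{(e)}(\xi)$ vanishes. The point $\infty$ is stationary if and only if the coefficient of $x^{2p-1}$ in $H$ vanishes.

\begin{lemma}\label{lem_stationary}
If every $j_c$ is zero or at least $e$, then the set of stationary points is finite and non-empty.
\end{lemma}

\begin{proof}
Let $b$ be the number of clusters with $j_c>0$. Then $b\geq3$, since $j_c<p$. At these clusters $H^{(e)}$ has order exactly $j_c-e$. So $H^{(e)}\neq0$, which gives finiteness.

Choose the coordinate so that $\infty$ is not stationary. The $e$-th derivative kills $x^{2p},\ldots,x^{2p+e-1}$, so $H^{(e)}$ has degree $2p-1-e$. It therefore has $(b-2)e>0$ zeros away from the $b$ clusters.
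\end{proof}

\subsection{A gluing theorem}

Part (i) of the next theorem deletes a critical value from a realizable passport, and part (ii) deletes a part. Neither needs any information on how the passport is realized.

\begin{theorem}\label{thm_gluing}
Fix a Frobenius datum and a realizable passport $\pi'$ of degree $d'<p$.
\begin{enumerate}[(i)]
\item Let $\pi'$ consist of $\pi_1',\ldots,\pi_n'$ and an extra $e$-cycle. Suppose that $\sum\delta_c=2D+e-1$, that every $j_c$ is zero or at least $e$, and that some stationary point is not a cluster. Then the passport $\pi=(\pi_1'\cup\mu_1,\ldots,\pi_n'\cup\mu_n)$ is realizable.
\item Let $\pi'=((e)\cup\pi_1',\pi_2',\ldots,\pi_n')$, and suppose that $\mu_1=(D)$. Let $\mu_0$ be a partition of $D+e$ in which no non-empty submultiset has sum divisible by $p$. If $\pi=(\pi_1'\cup\mu_0,\pi_2'\cup\mu_2,\ldots,\pi_n'\cup\mu_n)$ is a passport, then it is realizable.
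\end{enumerate}
\end{theorem}

We join $F$ to a realization of $\pi'$ at a node and argue as in Proposition \ref{prop_base}. The obvious equations now have too many solutions in characteristic $p$. We cut these down, without increasing the number of equations, by dividing some equations by powers of the smoothing parameter.

\begin{proof}
Put $d=D+d'$, let $\tau$ be a variable, and set
\[
\begin{array}{lllll}
\text{in case (i):}& l=e,& s=\tau,& t=\tau,& \kappa=2D-1,\\
\text{in case (ii):}& l=\ell(\mu_0),& s=\tau^e,& t=\tau^{D+e},& \kappa=D-1 .
\end{array}
\]
In both cases $l<p$.

\medskip\noindent{\bf The equations.} Put $y=tx$. Let $V$ be the free module of polynomials in $x$ with basis
\[
1,\ x,\ \ldots,\ x^D,\ x^Dy,\ \ldots,\ x^Dy^{d'} .
\]
For $U\in V$ with coordinates $U_0,\ldots,U_d$, put $U_F=\sum_{j\leq D}U_jx^j$ and $U_Y=\sum_{j\geq0}U_{D+j}y^j$. For $\tau=0$ we regard these as sections on two lines, joined at $x=\infty$ and $y=0$.

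Our unknowns are $\tau$, two elements $A,B\in V$, scalars $u_1,\ldots,u_n$, and one scalar for each part $m$ of $\pi$. The last is called $a_m$, $b_m$, or $\alpha_m$, according to whether the part comes from the Frobenius datum, from $\pi'$, or from $\mu_0$. Put
\[
P_i=\prod_{m\in\mu_i}(x-a_m)^m,\qquad Q_i=\prod_{m\in\pi_i'}(1-b_my)^m,\qquad \Pi(w)=\prod_{m\in\mu_0}(1-\alpha_mw)^m=\sum_r\Pi_rw^r .
\]
Let $C_i=u_iP_iQ_i$, except that $C_1=u_1\Pi(sx)Q_1$ in case (ii). These lie in $V$, and modulo $\tau$ we have $(C_i)_F=u_iP_i$ and $(C_i)_Y=u_iQ_i$. For the exceptional $C_1$, the identity $(sx)^{D+j}=\tau^{D(e-j)}x^Dy^j$ for $0\leq j\leq e$ gives instead
\begin{equation}\label{eq_C1}
(C_1)_F\equiv u_1,\qquad (C_1)_Y\equiv u_1\Pi_{D+e}\,y^eQ_1\pmod\tau .
\end{equation}
We impose the $n(d+1)$ scalar equations
\begin{equation}\label{eq_main}
A-\lambda_iB=C_i\qquad(i=1,\ldots,n).
\end{equation}
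Since $\pi$ has $(n-2)d+2$ parts, there are five more unknowns than equations.

\medskip\noindent{\bf The base point.} Choose $x$ so that $\infty$ is the given stationary point in case (i), and the cluster over $\lambda_1$ in case (ii). From now on we omit that cluster from the list of clusters. Choose the target coordinate so that $F(\infty)$ and the $\lambda_i$ are finite, and lift the $\lambda_i$ to $R$. By (P2), $\pi'$ is realized by a function $Y\in\FF(y)$ that has the required profiles over the $\lambda_i$ and takes the value $F(\infty)$ with multiplicity $e$ at $y=0$.

In case (ii) we also need the $\alpha_m$. By Newton's identities, $\Pi_1=\cdots=\Pi_{l-1}=0$ is equivalent over $\FF$ to
\begin{equation}\label{eq_moments}
\sum_{m\in\mu_0}m\,\alpha_m^r=0\qquad(1\leq r<l).
\end{equation}
These $l-1$ homogeneous equations have a non-zero solution. Every non-zero solution has $l$ distinct non-zero coordinates. Otherwise, by the Vandermonde determinant, the parts sharing one non-zero value would have sum divisible by $p$. So the solutions meet a coordinate hyperplane only in $0$, and hence form finitely many lines. On each line $\Pi_{D+e}$ takes every non-zero value, and does so finitely often.

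We obtain an $\FF$-point of \eqref{eq_main}, the \emph{base point}, at which $\tau=0$, $B_D=1$, $A_F/B_F=F$, and $A_Y/B_Y=Y$, and at which \eqref{eq_moments} holds in case (ii). A bar denotes the value at this point.

\medskip\noindent{\bf Relaxing the equations.} Let $h_i=\prod_{m\in\mu_i}(x-a_m)^{m-1}$, with $h_1=1$ in case (ii). By \eqref{eq_RH}, the monic polynomial $h=\prod h_i$ has degree $\kappa+l$. We have $\bar h=\prod(x-c)^{\delta_c}$. By \eqref{eq_jsum}, the sum of the $j_c$ is $2p+l-1$ in case (i) and $p+l-1$ in case (ii), so it is at least $l$.

Let $I=\{0,\ldots,l-1\}$ in case (i) and $I=\{1,\ldots,l-1\}$ in case (ii). For $r\in I$ choose a monic polynomial $\bar E_r\in\FF[x]$ of degree $\kappa+r$ that is divisible by $\prod(x-c)^{\delta_c-j_c}$. Since $\delta_c\equiv j_c\pmod p$, none of the integers $\delta_c-j_c+1,\ldots,\delta_c$ is divisible by $p$. So near each cluster, $\bar E_r/\bar B_F^2$ is congruent to a derivative modulo $(x-c)^{\delta_c}$. The sum of the $\delta_c+1$ over one color is at most $D$. By interpolation there are polynomials $\phi_{ir}$ of degree less than $D$ with
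\begin{equation}\label{eq_phi}
\bar u_i\big(\phi_{ir}'\bar B_F-\phi_{ir}\bar B_F'\big)\equiv\bar E_r\pmod{\bar h_i}.
\end{equation}
Lift them to $R$, introduce new unknowns $\varepsilon_r$ for $r\in I$, and replace $P_i$ by $P_i+\sum_r\varepsilon_r\phi_{ir}$ in the definition of $C_i$. The exceptional $C_1$ is left unchanged. Let $S$ be the power series ring over $R$ in all unknowns, centered at the base point with $\varepsilon=0$. Let $S'$ be its quotient by the relaxed equations \eqref{eq_main}.

\medskip\noindent{\bf Dividing the equations.} Consider the Wronskian $W=C_1'B-C_1B'\in S[x]$, with derivatives taken in $x$. By the shape of $C_1$ and $B$, the coefficient of $x^{\kappa+r}$ in $W$ has the form $s^rw_r$ with $w_r\in S$, for every $r\geq0$. Modulo $(p,\tau)$ we have
\begin{equation}\label{eq_w}
\begin{aligned}
\sum_rw_ry^r&\equiv y\Big(B_Y\frac{d(C_1)_Y}{dy}-(C_1)_Y\frac{dB_Y}{dy}\Big)&&\text{in case (i)},\\
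w_r&\equiv r\,u_1B_D\,\Pi_r&&\text{in case (ii)}.
\end{aligned}
\end{equation}
Division by $h$ therefore has the form $W=s^lqh+E$, with $\deg E<\kappa+l$ and $q\equiv w_l\pmod\tau$. For $1\leq r<l$, let $L_r(U)$ be the coefficient of $x^{\kappa+r}$ in $U\in S[x]$. Then
\[
L_r(E)=s^rv_r\qquad\text{with } v_r\in S \text{ and } v_r\equiv w_r\pmod\tau .
\]
In case (i), let $L_0(U)$ be the coefficient of $x^{-1}$ in $U/B^2$. This is computed in the ring $\varprojlim_j(S/\tau^j)((x^{-1}))$, in which $B$ is a unit. Since $W/B^2$ is a derivative, $L_0(W)=0$. Hence
\[
L_0(E)=-\tau^ev_0\qquad\text{with } v_0=L_0(qh).
\]
Put $T=S'/(v_r:r\in I)$. We have added $|I|$ unknowns and $|I|$ equations, so
\begin{equation}\label{eq_dim}
\dim T\geq6 .
\end{equation}

We claim that all $\varepsilon_r$ vanish in $T$. In $S'[x]$ we have $W=C_i'B-C_iB'$ for every $i$. The polynomial $h_i$ divides $P_i$ and $P_i'$, and the $h_i$ are pairwise comaximal. By the Chinese remainder theorem and \eqref{eq_phi},
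\[
E=\sum_{r\in I}\varepsilon_rE_r\quad\text{in }S'[x],
\]
where $E_r$ has degree less than $\kappa+l$ and reduces to $\bar E_r$. Since $\bar E_r$ is monic of degree $\kappa+r$, the matrix $(L_r(E_{r'}))_{r,r'\in I}$ is unitriangular modulo the maximal ideal. So it is invertible. All $L_r(E)$ vanish in $T$, and the claim follows. Thus the original equations \eqref{eq_main} hold in $T$.

\medskip\noindent{\bf The special fiber.} We show that $\dim T/pT\leq5$. Modulo $(p,\tau)$ the $v_r$ are algebraic functions of the unknowns, regular at the base point. So it suffices to bound the dimensions of two sets of $\FF$-solutions of \eqref{eq_main} in a Zariski neighborhood of the base point: those with $\tau\neq0$, and those with $\tau=0$ and all $v_r=0$.

If $\tau\neq0$, then $C_2$ and $C_3$ have no common zero as forms of degree $d$. So $A/B$ has degree $d$, and it is separable because $p\nmid d$. By (P1) and (P2) there are finitely many such functions up to $PGL_2$. The triple $(\tau,A,B)$ determines the other unknowns up to finitely many choices. So this set has dimension at most $1+3+1=5$.

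Let $\tau=0$, and put $f_F=A_F/B_F$ and $f_Y=A_Y/B_Y$. These have degrees $D$ and $d'$. The prescribed fibers of $f_F$ contribute at least $2D+e-1$ to $\sum(e_x-1)$ in case (i), and at least $2D-2+l$ in case (ii). Both numbers exceed $2D-2$, so $f_F$ is inseparable and Lemma \ref{lem_rigid} applies.

In case (i), $w_e\neq0$ near the base point. So $v_0=0$ says that $h\,dx/B_F^2$ has no residue at $\infty$. This form is $\eta_\infty$ times a $p$-th power that is a unit at $\infty$. Hence $\infty$ is stationary for $f_F$. By Lemmas \ref{lem_rigid} and \ref{lem_stationary} there are finitely many possibilities for $f_F$ up to automorphisms fixing $\infty$, and so finitely many values $f_F(\infty)=f_Y(0)$. By \eqref{eq_w}, the equations $v_1=\cdots=v_{e-1}=0$ say that $f_Y$ has multiplicity at least $e$ at $0$. By (P1) and (P2) there are finitely many possibilities for $f_Y$ up to automorphisms fixing $0$.

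In case (ii), the same two finiteness statements follow from \eqref{eq_C1}, Lemma \ref{lem_rigid}, (P1), and (P2). By \eqref{eq_w}, the equations $v_r=0$ are equivalent to \eqref{eq_moments}. Since $A$ and $B$ determine $\Pi_{D+e}$, they leave finitely many choices for the $\alpha_m$.

In both cases $(A,B)$ determines the other unknowns up to finitely many choices. The two automorphism groups and a common scalar give the bound $2+2+1=5$.

\medskip\noindent{\bf Conclusion.} By \eqref{eq_dim}, $T$ has a prime ideal not containing $p$. In its residue field $\tau\neq0$, since otherwise $A_F/B_F$ would violate (P1) in characteristic zero. Then $A/B$ has degree $d$ as above, and it realizes $\pi$ by \eqref{eq_main} and (P1).
\end{proof}

\section{The non-Euclidean case}

\begin{theorem}\label{thm_spherical}
Consider a convergent sequence of passports in which some color has two abundant sizes. If all its members are solvable in $G_k$ for the limit signature $k$, then infinitely many of them are realizable.
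\end{theorem}

\subsection{Three operations}

We first choose $\psi$. If $k$ is spherical, let $\psi$ be the quotient map of $\PP^1$ by the corresponding rotation group, so that $\nu_c=k_i$ for every cluster of color $i$. Otherwise number the colors so that $k_1\geq k_2$ and $k_i=1$ for $i\geq3$. Then let $\psi=x^{k_2}$, totally ramified over $\lambda_1$ and $\lambda_2$. Again $\nu_c=k_i$, except in color $1$ when $k_1>k_2$. We call this exception the \emph{spindle case}. As before $N=\deg\psi$ and $D=Np$. By (P2), $\psi$ exists in every characteristic $p>N$.

Let $\calS$ be the set of abundant pairs $(i,m)$. A multiset of abundant parts is a vector $\bfx\in\Z^\calS$. Define a linear map $\Phi\colon\R^\calS\to\R^{n+1}$ by
\[
\Phi(\bfx)=\Big(\sum_mm\,x_{1,m},\ \ldots,\ \sum_mm\,x_{n,m};\ \sum_{i,m}x_{i,m}\Big).
\]
Some color has two abundant sizes, so $\Lambda=\Phi(\Z^\calS)$ has finite index in $\Z^{n+1}$. Fix an even number $Q$ divisible by this index. Put
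\[
\bfn=(1,\ldots,1;n-2),\qquad \bfe=(0,\ldots,0;1).
\]
In the spindle case we need an \emph{auxiliary part} $a>0$ of color $1$, chosen so that the vector $\bfa=(a,0,\ldots,0;1)$ satisfies
\begin{equation}\label{eq_a}
\bfa-N\bfn\in\Lambda .
\end{equation}
To find it, start with any $a\equiv N\pmod{k_1}$. Then \eqref{eq_a} holds up to a multiple of $\bfe$. Changing $a$ by an abundant size of color $1$ changes this multiple by one, and adding a multiple of $Q$ makes $a$ positive. Outside the spindle case there is no auxiliary part and $\bfa=0$.

Below, passports have the colors $1,\ldots,n$ and possibly some extra cycles. When parts are added, the extra cycles are padded with ones.

\begin{lemma}\label{lem_operations}
For every $e\geq2$ there is a constant $C$ such that the following hold for every prime $p\geq C$ and every $\bfx\in\Z^\calS$ with all entries at least $C$.
\begin{enumerate}
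\item[(O1)] If $\Phi(\bfx)=D\bfn+(e+1)\bfe-\bfa$, then $\bfx$, the auxiliary part, and an extra $e$-cycle form a realizable passport.
\item[(O2)] If $\Phi(\bfx)=D\bfn+(1-e)\bfe-\bfa$, then a realizable passport of degree less than $p$ stays realizable when an extra $e$-cycle is deleted and $\bfx$ and the auxiliary part are added.
\item[(O3)] In the spindle case, if $\Phi(\bfx)=D\bfn+\bfa$, then a realizable passport of degree less than $p$ stays realizable when an auxiliary part is deleted and $\bfx$ is added.
\end{enumerate}
\end{lemma}

\begin{proof}
In each case the condition on $\Phi(\bfx)$ says that the result is a passport. We distribute the new parts among the clusters. Suppose that color $i$ has several clusters. Then $\nu_c=k_i$ is the greatest common divisor of its abundant sizes. So we can give each cluster parts of sum $p\nu_c$, and an equal share of each size up to a bounded error. The extra cycles count as further colors. Their clusters consist of ones, apart from one part $e$ in (O1).

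In each cluster, all parts with at most one exception are divisible by an integer $k'$ with $\nu_c\leq k'<p$. Suppose a proper non-empty submultiset had sum divisible by $p$. It or its complement avoids the exception, and so has sum at least $k'p\geq p\nu_c$. This is impossible, so we have a Frobenius datum. Proposition \ref{prop_base} gives (O1).

For (O3), take $\mu_1=(D)$ and let $\mu_0$ consist of the new parts of color $1$. They are divisible by $k_1$ and have sum $k_2p+a<k_1p$. So Theorem \ref{thm_gluing} (ii) applies.

For (O2) we check the hypotheses of Theorem \ref{thm_gluing} (i). We have $j_c=\sum_{m\in\mu_c}(m/\nu_c-1)$. If $C$ is large, this is large in the colors with two abundant sizes, and in color $1$ in the spindle case. In all other colors it is zero. By Lemma \ref{lem_stationary} stationary points exist, and we must keep one of them away from the clusters with $j_c=0$.

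If the new parts of a color are all ones, then $\psi$ is unramified over $\lambda_i$, and we can choose $\lambda_i$ after the stationary point. This settles the case $N=1$. For $N>1$ at most $3N$ clusters $\xi$ with $j_\xi=0$ remain. At least three clusters have $j_c>0$, and at most two colors have a single cluster. So some color with two abundant sizes $m<m'$ has two clusters $c_1,c_2$.

Move $m'$ parts of size $m$ from $c_1$ to $c_2$, and $m$ parts of size $m'$ back. Doing this $b$ times multiplies $H$ by $((x-c_1)/(x-c_2))^{b(m'-m)}$. Then $H^{(e)}(\xi)/H(\xi)$ is a polynomial in $b$ of degree $e$, with leading coefficient
\[
(m'-m)^e\Big(\frac1{\xi-c_1}-\frac1{\xi-c_2}\Big)^e\neq0 .
\]
So for some $0\leq b\leq3Ne$ none of the remaining clusters is stationary. For large $C$ these moves are possible and keep $j_{c_2}\geq e$.
\end{proof}

We need a supply of vectors $\bfx$. The map $\Phi$ is surjective, and the integral points form a lattice in its kernel. This gives the following rounding principle.
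\begin{enumerate}
\item[(R)] If $\mathbf y\in\R^\calS$ and $\mathbf v\in\Lambda$ satisfy $\mathbf v=\Phi(\mathbf y)+O(1)$, then $\mathbf v=\Phi(\bfx)$ for some $\bfx\in\Z^\calS$ with $\bfx=\mathbf y+O(1)$.
\end{enumerate}
The abundant parts $\bfx(\pi)$ of a member of the sequence satisfy $\Phi(\bfx(\pi))=d\bfn+\mathrm{const}$, and all their entries tend to infinity. Subtract a fixed preimage of the constant and divide by $d$. For one large member, this gives a vector $\bfu$ with positive entries and $\Phi(\bfu)=\bfn$. By (R) with $\mathbf y=D\bfu$, each operation can be performed for every large $p$ for which the required value of $\Phi$ lies in $\Lambda$.

\subsection{Proof of Theorem \ref{thm_spherical}}

Passing to a subsequence, assume that $d$ is constant modulo $NQ$. Congruences for primes are taken modulo $Q$, and such primes exist by Dirichlet's theorem.

\medskip\noindent{\bf A standard sphere and a standard removal.} Outside the spindle case all $k_i$ divide $N$, so there is an $e_0\geq2$ with $(e_0+1)\bfe-N\bfn\in\Lambda$. Apply (O1) with $e=e_0$ and $p\equiv-1$. In the spindle case choose $e_0\geq2$ with $e_0\equiv-1\pmod Q$. Apply (O1) with $p\equiv1$, and then (O3) with $p\equiv-1$; this is possible by \eqref{eq_a}.

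In both cases we get a realizable passport $Z$, say of degree $d_Z$. It consists of one extra $e_0$-cycle and of abundant parts, and every abundant size occurs in it.

By a \emph{removal} we mean (O2) with $p\equiv1$, followed in the spindle case by (O3) with $p\equiv-1$. By the choice of $e_0$, the required values of $\Phi$ lie in $\Lambda$ provided that
\begin{equation}\label{eq_removable}
(e-e_0-2)\,\bfe\in\Lambda .
\end{equation}
A removal deletes one extra $e$-cycle and adds only abundant parts. It changes the degree by $-d_Z$ modulo $NQ$.

\medskip\noindent{\bf A cover containing the rare parts.} Fix one member of the sequence, of degree $d_1$. The kernel of $G_\infty\to G_k$ is normally generated by the $g_i^m$ with $(i,m)\in\calS$. By solvability, $z^{d_1}\in G_\infty$ is therefore a product of one conjugate of $g_i^m$ for each rare part, and of conjugates of elements $g_i^{\pm m}$ with $(i,m)\in\calS$.

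By (P3) and Lemma \ref{lem_formal} applied to $Z$, the element $z^{d_Z}$ is a product of conjugates of abundant powers $g_i^m$, and each of these occurs. Multiplying by $z^{d_Z}$ often enough thus cancels all negative powers. We do so a multiple of $NQ$ times. Lemma \ref{lem_formal} then gives a rational function $f_0$ of degree $d_0\equiv d\pmod{NQ}$. Its passport consists of the rare parts, a multiset $\bfx_0$ of abundant parts, and some number $\sigma\geq0$ of extra $2$-cycles. By \eqref{eq_RH},
\[
\Phi(\bfx_0-\bfx(\pi))=(d_0-d)\bfn+\sigma\bfe ,
\]
and so $\sigma\bfe\in\Lambda$.

\medskip\noindent{\bf Making the extra cycles removable.} In the source of $f_0$ choose a general point $o$ and a small oriented circle through $o$. Join each of the $\sigma$ extra critical points to $o$ by an arc, oriented towards $o$. Choose these curves to be disjoint away from $o$ and to avoid the fibers over the $\lambda_i$. Subdivide them into $b\geq3$ edges, each mapped injectively by $f_0$. The resulting directed graph has $b$ vertices, each with exactly one outgoing edge.

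Graft a realization of $Z$ along each edge, with its extra critical point at the initial vertex. This is possible because the extra critical value of $Z$ can be placed anywhere outside the $\lambda_i$. The outgoing edge raises the local degree at a vertex by $e_0$, and each incoming edge raises it by $1$. So the local degree becomes $e_0+2+\sigma$ at $o$, and $e_0+2$ at every other vertex.

Using (P3), we obtain a realizable passport of degree $d_0+bd_Z$. It consists of the rare parts, abundant parts, and $b$ extra cycles, all satisfying \eqref{eq_removable}. After $b$ removals no extra cycle is left, and the degree is congruent to $d$ modulo $NQ$.

\medskip\noindent{\bf Reaching the given passport.} The $b$ removals consist of at least three operations. Perform all but the last three, with fixed primes. This gives a fixed realizable passport of degree $d_*$ with abundant parts $\bfx_*$. Let $\epsilon_1,\epsilon_2,\epsilon_3\in\{\pm1\}$ be the residues prescribed for the last three primes. Then $X=(d-d_*)/N$ is an integer congruent to $\epsilon_1+\epsilon_2+\epsilon_3$ modulo $Q$.

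We use Vinogradov's theorem in the following form, which is a special case of \cite[Cor.~1.7]{GT}. Let $Q$ be even, and fix a non-empty open subset $U$ of the open standard $2$-simplex. Then every large $X\equiv\sum\epsilon_j\pmod Q$ is a sum of primes $p_j\equiv\epsilon_j$ with $(p_1,p_2,p_3)/X\in U$.

Choose $U$ so that $p_1/X$ is bounded below, $p_2>3Np_1$, and $p_3>3Np_2$. For large $d$, each prime then exceeds the degree reached before it is used. Let $\mathbf v_j=Np_j\bfn+O(1)\in\Lambda$ be the values of $\Phi$ required by the three operations. Put $\mathbf y=\bfx(\pi)-\bfx_*$. The operations preserve \eqref{eq_RH} and end in degree $d$ with the same rare parts as $\pi$. Hence $\mathbf v_1+\mathbf v_2+\mathbf v_3=\Phi(\mathbf y)$.

By (R) there are integral vectors $\bfx_j=(p_j/X)\mathbf y+O(1)$ with $\Phi(\bfx_j)=\mathbf v_j$ for $j=1,2$. Then $\bfx_3=\mathbf y-\bfx_1-\bfx_2$ has the same two properties. All entries of the $\bfx_j$ tend to infinity with $d$. So Lemma \ref{lem_operations} applies three times for large $d$, and the result is $\pi$. \qed

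\section{The Euclidean case}\label{sec_euclid}

\begin{theorem}\label{thm_euclid}
Consider a convergent sequence of passports in which every color has one abundant size. Suppose that all its members are solvable in $G_k$ for the limit signature $k$. If there are exactly four defects and $k$ is not of type $(2,2,2,2)$, suppose also that the largest divisor of $d$ prime to $6$ tends to infinity. Then infinitely many members are realizable.
\end{theorem}

\subsection{The area form}

Give $\PP^1$ a flat metric of area $1$ with cone angle $2\pi/k_i$ at $\lambda_i$. Its holonomy identifies $\Delta=G_k/\langle z\rangle$ with a crystallographic group, and $\PP^1=\CC/\Delta$. Let $O_i\subset\CC$ be the preimage of $\lambda_i$, and let $\Omega$ be the lattice of translations in $\Delta$. It has covolume $2$, $3$, $4$, or $6$, and any two rotation centers differ by an element of $\frac16\Omega$.

The parts $m\neq k_i$ are the same for all members of the sequence. By \eqref{eq_GB} they satisfy $\sum(1-m/k_i)=2$. So, for any distinct points $x_m$, the metric $\prod|x-x_m|^{m/k_i-1}|dx|$ defines a flat sphere $\Sigma$ with cone angles $2\pi m/k_i$. Scale it to have area $1$. Cut it along disjoint arcs from a base point to the cone points, and develop the resulting disc into $\CC$.

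Number the defects $1,\ldots,r$ in their order along the boundary. Since each term $1-m/k_i$ is less than $1$, and the non-defects give negative terms, we have $r\geq3$. Let $i(j)$ be the color of the $j$-th defect, and let $\zeta_j\neq1$ be the root of unity given by its cone angle. For $Q=(Q_1,\ldots,Q_r)\in\CC^r$, let $R_j$ be the rotation with center $Q_j$ and multiplier $\zeta_j$. Put
\[
V=\{Q\in\CC^r: R_1\cdots R_r=\mathrm{id}\}\big/\text{translations}.
\]
Since $\prod\zeta_j=1$, the condition is one linear equation with coefficients in $\Z[\zeta_1,\ldots,\zeta_r]$. So $V$ has complex dimension $r-2$, and the solutions in $\Omega^r$ give a full lattice $L\subset V$.

For $Q\in V$ choose any point $P_r$ and put $P_{j-1}=R_jP_j$, so that $P_0=P_r$. Let
\[
\calA(Q)=\frac12\sum_{j=1}^r Q_j\times(P_j-P_{j-1})
\]
be the signed area of the polygon $P_0Q_1P_1\cdots Q_rP_r$. Here $\times$ is the determinant on $\R^2=\CC$.

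\begin{lemma}\label{lem_area}
\begin{enumerate}[(i)]
\item $\calA$ is a quadratic form on $V$, independent of $P_r$. A flat sphere with holonomy $R_1,\ldots,R_r$ around the defects, and trivial holonomy around its other cone points, has area $\calA(Q)$.
\item A passport of degree $d$ with these defects is solvable in $G_k$ if and only if $\calA(Q)=d$ for some $Q\in V$ with $Q_j\in O_{i(j)}$ for all $j$.
\item The form $2\calA$ is integral on $L$, non-degenerate, and unimodular at all primes $\ell\geq5$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\omega=\frac12P\times dP$ be the standard primitive of the area form. Consider the maps $(P,t)\mapsto(RP,t+\chi(P))$ of $\CC\times\R$, where $R$ is an orientation-preserving isometry and $d\chi=R^*\omega-\omega$. They form a central extension of the isometry group by the vertical translations. A rotation has a unique lift for which $\chi$ vanishes at its center. These lifts are compatible with powers and with conjugation. For the lift of $R_j$, the value $\chi(P)$ is the integral of $\omega$ along the broken line $P,Q_j,R_jP$. So the product of the lifts of $R_1,\ldots,R_r$ is the vertical translation by $-\calA(Q)$. In particular $\calA$ is independent of $P_r$.

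For a flat sphere, apply Stokes' theorem to the developed disc. The two sides of a cut differ by the holonomy $R$ around its cone point. Since $R^*\omega-\omega$ is exact, their contribution is unchanged when the cut is straightened, and it vanishes if $R=\mathrm{id}$. This proves (i).

The lifts define a homomorphism from $G_k$ to the central extension. By the same computation for $\CC/\Delta$, it sends $z$ to the vertical translation by $-1$. For a defect $m$ of color $i$, the conjugates of $g_i^m$ map onto the lifts of the rotations by $2\pi m/k_i$ about the points of $O_i$. This proves (ii).

For $Q\in\Omega^r$ and $P_r=0$ all $P_j$ lie in $\Omega$, which gives integrality. Since $\zeta_j\neq1$, the points $P_j$, with $j$ taken modulo $r$, can be chosen freely and determine the $Q_j$. The relation $P_{j-1}-Q_j=\zeta_j(P_j-Q_j)$ gives
\[
(P_{j-1}-Q_j)\times d(P_{j-1}-Q_j)=(P_j-Q_j)\times d(P_j-Q_j).
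\]
Using this to eliminate $dQ_j$, we find
\[
d\calA=\sum_j(Q_j-Q_{j+1})\times dP_j .
\]
So $d\calA$ vanishes only when all $Q_j$ agree, that is, at $0\in V$. For $\ell\geq5$ the $1-\zeta_j$ are invertible on $\Omega\otimes\Z_\ell$ and $\times$ is unimodular. Hence the same argument works modulo $\ell$.
\end{proof}

\subsection{A lemma on lattice points}

We use the following theorem of Heath-Brown \cite[Thm.~4]{HB}. Let $q$ be a non-degenerate integral quadratic form in $\rho\geq4$ variables, and let $w$ be a smooth function with compact support. Then, as $d\to\infty$,
\begin{equation}\label{eq_HB}
\sum_{v\in\Z^\rho,\ q(v)=d}w\big(v/\sqrt d\,\big)=\sigma_\infty(w)\prod_\ell\sigma_\ell(d)\cdot d^{\rho/2-1}+O\big(d^{(\rho-1)/4+\epsilon}\big).
\end{equation}
Here $\sigma_\ell(d)$ is the $\ell$-adic density of solutions, and $\sigma_\infty(w)$ is the integral of $w$ against the natural measure on $\{q=1\}$.

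\begin{lemma}\label{lem_lattice}
Let $r\geq4$, and let $U\subset V$ be an open set meeting $\{\calA=1\}$. Let $v$ run through a sequence in a fixed coset of $L$ in $\frac16L$, and put $L'=L+\Z v$ and $d=\calA(v)>0$. Let $u$ be the largest integer with $v\in uL'$ such that $\calA$ is anisotropic at every prime factor of $u$. If $d/u^2\to\infty$, then eventually there is a vector $v'\in\pm v+L$ with $\calA(v')=d$ and $v'/\sqrt d\in U$.
\end{lemma}

\begin{proof}
The group $L'/L$ is cyclic of order dividing $6$. So $X=\pm v+L$ is the set of vectors of $L'$ that generate it. We have $v/u\in X$ and $uX\subset X$, so we may assume $u=1$.

Take $w\geq0$ supported in $U$ with $\sigma_\infty(w)>0$. Apply \eqref{eq_HB} to an integral multiple of $\calA$ on each lattice between $L$ and $L'$. By inclusion and exclusion the same formula holds for $X$, with $\sigma_\ell$ the density of solutions in the $\ell$-adic closure of $X$. The rank is $\rho=2r-4\geq4$, so it suffices to show that $\prod\sigma_\ell\gg d^{-\epsilon}$.

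For $\ell$ outside a fixed finite set, count the non-singular solutions modulo $\ell$. This gives $\sigma_\ell\geq1-O(\ell^{-2})$ if $\ell\nmid d$, and $\sigma_\ell\geq1-O(\ell^{-1})$ otherwise. The product of these factors is $\gg d^{-\epsilon}$.

For each remaining prime we show that $\sigma_\ell\gg1$. Fix a large constant $C$. If $v\notin\ell^CL'$, the gradient of $\calA$ at the solution $v$ has bounded valuation, and Hensel's lemma gives the bound. If $v\in\ell^CL'$, then $\calA$ is isotropic at $\ell$, because $u=1$. Moreover $\ell$ does not divide $[L':L]$, so $X$ is dense in $L'\otimes\Z_\ell$. The number $d$ is divisible by a high power of $\ell$. So Hensel's lemma applies at a fixed primitive isotropic vector.
\end{proof}

\subsection{Proof of Theorem \ref{thm_euclid}}

Let $Q^0$ be the developed positions of the defects of $\Sigma$, so that $\calA(Q^0)=1$. Take a geodesic triangulation of $\Sigma$ whose vertices include the cone points. Perturb $Q^0$ subject to $R_1\cdots R_r=\mathrm{id}$, and perturb the developed positions of the other cone points arbitrarily. Keep one developed position of each remaining vertex, and extend equivariantly for the new holonomy. The triangles stay non-degenerate and glue to a flat sphere. Its cone angles vary continuously and are fixed modulo $2\pi$, so they do not change.

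Hence there are a neighborhood $U$ of $Q^0$ in $V$ and a constant $c>0$ with the following property. Let $Q$ be obtained from a point of $U$ by an orientation-preserving similarity of ratio $\sqrt d$. Then $Q$ comes from a flat sphere with the cone angles of $\Sigma$, and each of the other cone points can be made to develop to any point of some disc of radius $c\sqrt d$.

By Lemma \ref{lem_area} (ii), each member of the sequence gives a vector $Q\in V$ with $Q_j\in O_{i(j)}$ and $\calA(Q)=d$. We claim that, along a subsequence, $Q$ can be chosen similar to a point of $U$ with ratio $\sqrt d$. If $r=3$, then $V$ is a complex line and this is automatic.

Let $r\geq4$. We have $Q\in\frac16L$, and we may assume that its class modulo $L$ is constant. If $r\geq5$, the form has rank at least $6$ and is isotropic at every prime. The same conclusion holds for $r=4$ and type $(2,2,2,2)$, since collinear configurations have area zero. In the remaining case, Lemma \ref{lem_area} (iii) shows that the form can be anisotropic only at $2$ and $3$. So $d/u^2\to\infty$ in all cases, and Lemma \ref{lem_lattice} applies. After a change of sign it gives a vector in $Q+L$. Since each $O_i$ is invariant under $\Omega$, this proves the claim.

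For large $d$, every disc of radius $c\sqrt d$ meets every $O_i$. So there is a flat sphere with the cone angles of $\Sigma$ and with holonomy in $\Delta$, in which every cone point of color $i$ develops into $O_i$. It has area $d$ by Lemma \ref{lem_area} (i). The developing map descends to a holomorphic map of degree $d$ from this sphere to $\CC/\Delta=\PP^1$. Its local degree is $m$ at the cone point belonging to the part $m$. The local degree is $k_i$ at all other points over $\lambda_i$, and $1$ elsewhere. So the map realizes the given passport. \qed

\section{The realizability problem}

\subsection{Proof of Theorems \ref{thm_main} and \ref{thm_tropical}}\label{sec_proofs}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Lemma \ref{lem_formal} shows that (i) implies (ii), and (ii) trivially implies (iii). Suppose that no constant $K$ works. Then for every $K$ there is a non-realizable passport of degree at least $K$, with parts at most $M$, that satisfies (iii) and is not $K$-special.

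We first bound the number of colors. As long as two partitions each contain at least $3d/4$ ones, replace them by a single partition containing their parts greater than $1$. By (P3) the passport stays non-realizable. At the end all partitions but at most one contribute more than $d/8$ to \eqref{eq_RH}, so $n\leq16$.

Pass to a convergent subsequence, with limit signature $k$. Every merged partition has at least $d/2$ ones, so its entry in $k$ is $1$. Hence $k$ also defines a signature for the original passports, with the same group and the same defects. The number of defects is constant along the sequence. By (iii) and Section \ref{sec_sequences}, all but finitely many members are solvable in $G_k$. Now Theorem \ref{thm_spherical} or Theorem \ref{thm_euclid} applies. The additional hypothesis of the latter holds because the passports are not $K$-special and $K\to\infty$. So some member is realizable, a contradiction.
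\end{proof}

We also verify the count of special passports. For a Euclidean signature with four defects, \eqref{eq_GB} bounds the number and the sizes of the parts $m\neq k_i$ by absolute constants. So there are boundedly many such passports in each degree, and there are $O((\log x)^2)$ admissible degrees up to $x$.

\begin{proof}[Proof of Theorem \ref{thm_tropical}]
Let $v$ be a vertex at which $\varphi$ has local degree $d$. Over each tangent direction at $\varphi(v)$, the dilation factors $d_\varphi(h)$ of the half-edges $h$ at $v$ form a partition of $d$. Since $v$ has weight zero and $\varphi$ is effective, the number
\[
2d-2-\sum_h\big(d_\varphi(h)-1\big)
\]
is non-negative. Adding this many extra $2$-cycles gives the local passport at $v$. Its parts are at most $M$. The local Hurwitz number at $v$ is non-zero exactly when this passport is realizable. So the equivalence follows from Theorem \ref{thm_main} and Lemma \ref{lem_formal}. The last assertion follows from \cite[Thm.~1]{UZ}, which states that $(\Gamma,D)$ is realizable if and only if it has a tree cover with non-zero local Hurwitz numbers.
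\end{proof}

\subsection{Why the hypotheses are necessary}\label{sec_examples}

\begin{example}[Large parts]
For odd $a\geq7$, consider the passport of degree $a^2$
\[
\pi=\big((a^a),\ (a^a),\ (a+1,a-1,1^{a^2-2a})\big),
\]
where exponents denote repetitions. A realization can be normalized to be $h^a$ with $\deg h=a$. It then has no point of multiplicity $a+1$, so $\pi$ is not realizable.

Nevertheless $\pi$ satisfies (ii). If $k_3\leq6$, replace the parts $a+1$ and $1$ by $a+1-k_3$ and $1+k_3$. This does not change the equation in $G_k$. The new passport is realized by $h^a$, where $h$ has degree $a$ and has critical points of multiplicities $a+1-k_3$, $a-1$, and $1+k_3$ over three $a$-th roots of unity. Such an $h$ exists, since every passport of odd degree $a$ containing $(a-1,1)$ is realizable \cite[Prop.~5.3]{EKS}. If $k_3>6$, Example \ref{ex_dihedral} applies. So the principle can fail as soon as one part exceeds $\sqrt d$.
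\end{example}

\begin{example}[Special passports]
For $d=2^j\geq8$, let
\[
\pi(d)=\big((2^{d/2}),\ (4^{d/4}),\ (5,4^{d/4-2},1,1,1)\big).
\]
A realization with critical values $0,\infty,1$ is a square $h^2$. The third partition then splits into the profiles of $h$ over $1$ and $-1$. For $d=8$ this is impossible. For $d\geq16$ both halves have sum divisible by $4$, so $5,1,1,1$ lie in the same half, and $h$ realizes $\pi(d/2)$. By induction no $\pi(d)$ is realizable.

Now compose the Chebyshev polynomial of degree $4$ with iterates of the degree $2$ self-covering of the orbifold $(2,4,4)$. This realizes $\big((2^{d/2}),(4^{d/4}),(4^{d/4-1},2,1,1)\big)$. So $z^d$ is a product of four conjugates of $g_3$ in $G_{(2,4,4)}$. Since $g_3^5=g_3$, the passport $\pi(d)$ is solvable in this group. For fixed $K$ and large $d$, every signature for which $\pi(d)$ has at most $K$ defects divides $(2,4,4)$ entrywise, so its group is a quotient of $G_{(2,4,4)}$. Thus $\pi(d)$ satisfies (iii) but not (i).
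\end{example}

\end{document}
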